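\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\de}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rmk}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem*{thm*}{Theorem}
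\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of almost everywhere regularity]{The failure of almost everywhere regularity for\\ minimizers of smooth elliptic integrands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an integral current minimizing a smooth elliptic integrand can have a singular set of positive measure, in every dimension $m\ge2$ and every codimension $n\ge8$. The integrand is uniformly convex and arbitrarily close to the area in the $C^\infty$ topology. For $n\ge10$ it is also translation invariant.

As an application, we obtain an analytic Jordan curve in $\R^{10}$ whose unique minimizer has infinite genus and carries nearly all of its mass on the singular set.
\end{abstract}

\maketitle

\section{Introduction}

The theory of integral currents of Federer and Fleming \cite{FF} is not tied to the area. It solves Plateau's problem for the functionals
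\[ \mathbf F(T)=\int F(p,\vec T(p))\,d\|T\|(p) \]
with an elliptic integrand $F$. In 1968 Almgren \cite{Alm68} showed that ellipticity also produces regularity: a minimizer is smooth wherever it is close enough to a plane of multiplicity one (see also \cite[Section~5.3]{Fed} and \cite{SS}). As a consequence, the regular set of an $m$-dimensional minimizing current is open and dense in its support, away from the boundary. The singular set is moreover $\mathcal H^m$-negligible in the settings where higher multiplicity can be avoided, namely for minimizing sets, for chains modulo two and for currents of codimension one. In the last case it is even $\mathcal H^{m-2}$-negligible \cite{ASS}.

In higher codimension several sheets can collapse onto one plane, and a dense open set may well have small measure. For the area this difficulty has been overcome. The singular set of a mass minimizing current has dimension at most $m-2$, by the work of Almgren \cite{Alm00}, revisited by De Lellis and Spadaro \cite{DS}. For $m=2$ it is discrete, by Chang \cite{Cha} and De Lellis, Spadaro and Spolaor \cite{DSS}.

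For stationary integral varifolds, the same gap between density and full measure was left by Allard \cite{All} (see \cite{BDD} for a recent account). Pigati and Rivi\`ere \cite{PR} closed it for two-dimensional varifolds with a weakly conformal parametrization and a stationarity property which localizes in the domain: these are branched minimal immersions with constant multiplicity. One of their tools is the fact that a nonconstant holomorphic function has finite order of vanishing. Two recent preprints of OpenAI \cite{OA1,OA2} announce the general statement: in Euclidean space, the singular set of a stationary integral varifold is negligible, and has in fact dimension at most $m-1$.

There remains the question raised by Almgren's first theorem: \emph{is a current which minimizes a smooth elliptic integrand regular almost everywhere?} To our knowledge it has been open in higher codimension, even for small perturbations of the area. We answer it in the negative. The following statement is contained in Theorem \ref{main} and Corollary \ref{positive} below.

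\begin{thm*}
Let $m\ge2$ and $n\ge10$. Every $C^\infty$-neighborhood of the area contains an even, translation invariant, uniformly convex integrand $F$ which admits an $m$-dimensional minimizing cycle $T$ in $\R^{m+n}$ with
\[ \mathcal H^m(\Sing T)>0. \]
The same holds for $n\ge8$ if $F$ is allowed to depend on the point.
\end{thm*}

The singular set can be prescribed. It is a copy of $\de K\times\R^{m-2}$, where $K$ is any compact connected subset of the unit disk, with more than one point and connected complement. The current is calibrated, and it has density two at its singular points, the least value allowed by the multiplicity one theory. The varifold induced by $T$ is $F$-stationary. Hence neither Almgren's dimension bound nor the almost everywhere regularity of stationary integral varifolds survives a smooth perturbation of the integrand, however small.

The singularities are not just tangencies between smooth sheets. For $m=2$, every neighborhood of a singular point contains infinitely many handles of the regular part, so that no local description by finitely many branched disks is possible. They also occur in the most classical boundary value problem (see Theorem \ref{plateau}).

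\begin{corollary*}
For every $\eps>0$ there are a uniformly convex integrand in $\R^{10}$, as close to the area as we wish in $C^\infty$, and a real analytic Jordan curve which bounds exactly one minimizing integral current. The regular part of this current is a connected surface of infinite genus and carries less than a fraction $\eps$ of the mass.
\end{corollary*}

Let us explain the mechanism informally. We build $T$ as the graph of a two-valued solution of a Beltrami system
\[ \db W=\mu(z)\,\de W,\qquad W\in\C^4, \]
with a small smooth matrix $\mu$. Such graphs turn out to be calibrated by the K\"ahler form, for a suitable integrand. We want $W$ to vanish exactly on $K$. In a conformal coordinate $\zeta=s+it$ on the complement of $K$, with $s\to0$ at $K$, we use modes which behave like $e^{k\zeta}$, and the frequency $k$ has to diverge as $s\to0$. In a sum of holomorphic modes the opposite happens, since the lower frequency takes over when $s$ decreases. However, $\db$ acting on $\C^4$ has a fourfold characteristic root. A small perturbation splits this root by an amount which is very sensitive to $k$, and near one chosen frequency the decay rate becomes a \emph{decreasing} function of $k$. The solution can then be passed to higher and higher modes, at an exponentially small cost.

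The closest earlier work, and the origin of the ideas we use, are the following.
\begin{itemize}
\item The linear mechanism just described, with the gluing of modes, is due to Pli\'s \cite{Pli}, who used it to disprove unique continuation for smooth elliptic equations (see also \cite[Section~13.6]{Hor}). We prove from scratch the version we need. Its coefficients vanish to infinite order at $s=0$, which lets us move it to an arbitrary continuum, and they vanish on infinitely many annuli, which lets us insert branch points.
\item The use of the K\"ahler form as a calibration goes back to Federer \cite[5.4.19]{Fed}. The families of planes which we calibrate are elliptic structures in the sense of Gromov \cite{Gro}. They do not come from an almost complex structure, whose curves are regular by Rivi\`ere and Tian \cite{RT}.
\item For the area of a smooth Riemannian metric, Simon \cite{Sim} and Liu \cite{Liu} constructed stable and minimizing examples, respectively, with fractal singular sets. These have codimension at least two. De Lellis, De Philippis and Hirsch \cite{DDH} found a minimizing surface whose handles accumulate at one boundary point. For singular stationary varifolds see also \cite{DHLS}.
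\item In the anisotropic setting, De Rosa and Tione \cite{DT} proved that stationary Lipschitz graphs are regular almost everywhere, for a class of integrands containing a neighborhood of the area. Our examples show that this does not extend to integral varifolds. A singular minimizer of a smooth strongly polyconvex functional in two dimensions was recently found by Guerra and Tione \cite{GT}.
\end{itemize}
We do not settle the codimensions $2\le n\le7$, nor the case of real analytic integrands.

The paper is organized as follows.
\begin{itemize}
\item In Section \ref{basicsec} we associate an integrand with every small Beltrami coefficient (see Proposition \ref{integrand}).
\item In Section \ref{freqsec} we multiply the frequency of a solution by four across a thin cylinder (see Proposition \ref{block}).
\item In Section \ref{contsec} we iterate this step, add branch points and move the resulting solution to the complement of $K$ (see Theorem \ref{twovalued}).
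\item In Section \ref{gensec} we construct the minimizing current, and in Section \ref{platsec} we treat Plateau's problem.
\item The appendix contains two standard facts from complex analysis.
\end{itemize}

\section{First properties of integrands close to the area}\label{basicsec}

We denote by $\G\subset\bigwedge_m\R^{m+n}$ the compact manifold of unit simple $m$-vectors, by $\D\subset\C$ the open unit disk and by $|A|$ the Lebesgue measure of a set $A\subseteq\C$. For currents we follow \cite{Fed}.

\begin{definition}[integrands]
An \emph{integrand} is a smooth function $F:\R^{m+n}\times\G\to(0,\infty)$. The area corresponds to $F\equiv1$. We say that $F$ is \emph{even} if $F(p,-\Pi)=F(p,\Pi)$, and \emph{translation invariant} if it does not depend on $p$. It is \emph{uniformly convex} if, for some $c>0$, each $F(p,\cdot)$ extends to a positively $1$-homogeneous function $\bar F_p$ on $\bigwedge_m\R^{m+n}$, smooth outside the origin, such that $\bar F_p-c|\cdot|$ is convex. \hfill\qedsymbol
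\end{definition}

Uniformly convex integrands are elliptic in the sense of Almgren (see \cite[5.1.2]{Fed}).

\begin{definition}[minimizing cycles and singular set]
A locally integral current $T$ with $\de T=0$ is an \emph{$F$-minimizing cycle} if $\mathbf F(T\res U)\le\mathbf F((T+Q)\res U)$ for every bounded open set $U$ and every integral cycle $Q$ supported in $U$. A point of $\spt T\setminus\spt\de T$ is \emph{regular} if, near it, $T$ is an integer multiple of a smooth embedded oriented submanifold. The remaining points of $\spt T\setminus\spt\de T$ form the set $\Sing T$. \hfill\qedsymbol
\end{definition}

\begin{lemma}[convexity near the area]\label{convex}
If $\|F-1\|_{C^2}$ is small enough, then $F$ is uniformly convex.
\end{lemma}

\begin{proof}
Using a tubular neighborhood of $\G$ and a cut-off, extend $F(p,\cdot)-1$ to the unit sphere with a comparable $C^2$ norm. Let $g$ be the $1$-homogeneous extension of the result. At a unit vector $v$, the Hessian of $g$ is small and annihilates $v$, while the Hessian of $|\cdot|$ is the projection onto $v^\perp$. Thus $\bar F_p:=|\cdot|+g$ works with $c=\frac12$.
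\end{proof}

\begin{rmk}[calibrations]\label{calib}
Let $\Omega$ be a constant $m$-form such that $\Omega(\Pi)\le F(p,\Pi)$ for all $p$ and $\Pi$. If equality holds at $(p,\vec T(p))$ for $\|T\|$-a.e. $p$, then the cycle $T$ is $F$-minimizing. Indeed, $Q(\Omega)=0$ for every compactly supported cycle $Q$, so
\[ \mathbf F((T+Q)\res U)\ge((T+Q)\res U)(\Omega)=(T\res U)(\Omega)=\mathbf F(T\res U). \]
We say in this case that $T$ is \emph{calibrated} by $\Omega$. \hfill\qedsymbol
\end{rmk}

For $n\ge10$ we write
\[ \R^{m+n}=(\C\times\R^{m-2})\times(\C^4\times\C\times\R^{n-10}), \]
with coordinates $(z,\tau)$ on the first bracket and $(y,f)$ on $\C^4\times\C$. Let $\omega$ be the K\"ahler form in the variables $(z,y,f)$ and set
\[ \Omega:=\omega\wedge d\tau_1\wedge\dots\wedge d\tau_{m-2}. \]
By Wirtinger's inequality, $\Omega\le1$ on $\G$, with equality on the product of a complex line with $\R^{m-2}$. Given a real linear map $A$ from the first bracket to the second, we call $|A|$ its operator norm and $\Pi(A)\in\G$ its graph, oriented by the projection onto the first bracket. We fix $\delta_0>0$ such that $\Omega(\Pi(A))>0$ whenever $|A|\le4\delta_0$.

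For $n\ge8$ we use the same notation with the variable $f$ omitted and $\R^{n-8}$ in place of $\R^{n-10}$. We refer to this as the \emph{reduced setting}.

\begin{proposition}[the integrand of a Beltrami system]\label{integrand}
Let $0<\delta<\delta_0$, $r\ge2$ and $\eps>0$. If $\mu\in C^\infty_c(\D,\C^{4\times4})$ has a small enough $C^r$ norm, there is an even, translation invariant, uniformly convex integrand $F\ge\Omega$ with $\|F-1\|_{C^r}<\eps$ and the following property. For $z\in\C$ and $\xi\in\C^4$, the equality $F=\Omega$ holds on the graph of
\[ A_{z,\xi}:=\big(\xi\,dz+\mu(z)\xi\,d\bar z,\ \delta z\,dz,\ 0\big), \]
provided that either $\mu(z)=0$ or $|\xi\,dz+\mu(z)\xi\,d\bar z|\le\delta$.

In the reduced setting the same is true, with the entry $\delta z\,dz$ omitted, for an integrand which depends on the coordinate $z$ of the point. The equality then holds at the points with coordinate $z$.
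\end{proposition}

\begin{proof}
Let $\xi(A)\in\C^4$ and $\phi(A)\in\C$ be the $\de_z$-derivatives of the $y$-component and of the $f$-component of $A$. Fix a smooth function $\vartheta$ with compact support in $\{|A|<4\delta\}$, equal to $1$ on $\{|A|\le2\delta\}$. We define
\[ \Psi(A):=A-\vartheta(A)\big(\mu(\delta^{-1}\phi(A))\,\xi(A)\,d\bar z,\ 0,\ 0\big), \]
\[ g(\Pi(A)):=\Omega(\Pi(A))-\Omega(\Pi(\Psi(A))). \]
The function $g$ has compact support in the open set $\mathcal U:=\{\Pi(A):|A|<4\delta\}$. Extended by zero, it is smooth on $\G$ and its $C^r$ norm tends to zero with $\|\mu\|_{C^r}$. Let
\[ F(\Pi):=1+g(\Pi)+g(-\Pi). \]
For small $\mu$ this is an even integrand with $\|F-1\|_{C^r}<\eps$, and it is uniformly convex by Lemma \ref{convex}.

The negative of a plane $\Pi(A)$ never lies in $\mathcal U$, because of its orientation. Hence, for every $A$,
\begin{equation}\label{eq:defect}
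F(\Pi(A))-\Omega(\Pi(A))=1-\Omega(\Pi(\Psi(A)))\ge0.
\end{equation}
On $-\mathcal U$ we have $F>0>\Omega$, and outside $\mathcal U\cup(-\mathcal U)$ we have $F=1\ge\Omega$. So $F\ge\Omega$ everywhere.

Finally, $\delta^{-1}\phi(A_{z,\xi})=z$. If $\mu(z)\neq0$, then $|z|<1$ and our assumption gives $|A_{z,\xi}|\le2\delta$. In both cases we obtain $\Psi(A_{z,\xi})=(\xi\,dz,\delta z\,dz,0)$, which is complex linear. Thus \eqref{eq:defect} is an equality for $A=A_{z,\xi}$.

In the reduced setting we replace $\mu(\delta^{-1}\phi(A))$ with $\mu(z)$ in the definition of $\Psi$, and the proof is the same.
\end{proof}

\section{Raising the frequency on a cylinder}\label{freqsec}

In this section $\zeta=s+it$, with $t\in S^1=\R/2\pi\Z$, and we study the system
\begin{equation}\label{eq:system}
\db w=\mu\,\de w+\nu w,\qquad w\in\C^4,\quad\mu,\nu\in\C^{4\times4}.
\end{equation}
The constants $c,C>0$ are absolute and $C_r$ depends only on $r$. Our goal is the following result.

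\begin{proposition}[quadrupling the frequency]\label{block}
Let $J$ be a large enough integer, $J^{-1/16}\le L\le1$, $s_0\in\R$ and $v\in\C^4\setminus\{0\}$. There are smooth $\mu,\nu,w$ on $[s_0,s_0+L]\times S^1$, satisfying \eqref{eq:system}, such that:
\begin{itemize}
\item[(i)] $\mu$ and $\nu$ vanish within distance $L/12$ of the two boundary circles, and
\[ \|\mu\|_{C^r}+\|\nu\|_{C^r}\le C_rJ^{-1/8}L^{-r}\quad\text{for all }r\ge0; \]
\item[(ii)] $w$ never vanishes, $w=e^{J^2\zeta}v$ near $s=s_0+L$, and $w=e^{4J^2\zeta}v'$ near $s=s_0$, for some constant vector $v'$;
\item[(iii)] if $M_-$ and $M_+$ are the values of $|w|$ at $s=s_0$ and at $s=s_0+L$, then
\[ |w|+J^{-2}|\nabla w|\le CM_+,\qquad M_-\le e^{-J^2L/2}M_+. \]
\end{itemize}
\end{proposition}

We can assume $s_0=0$. It also suffices to treat a single vector $v\ne0$, since we can multiply $w$ by a positive constant and by a unitary matrix, conjugating $\mu$ and $\nu$ accordingly.

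\subsection{Exact modes}

We introduce the affine function
\[ x=x(s):=J\Big(\frac52-\frac{2s}L\Big), \]
which \emph{increases} from $J/2$ to $5J/2$ as $s$ decreases from $L$ to $0$. Fix $\theta\in C^\infty_c((\frac23,\frac73))$ with $0\le\theta\le1$ and $\theta=1$ on $[\frac34,\frac94]$, and let
\[ b:=J^{-1/8}\theta(x/J),\qquad\Lambda:=LJ^{1/8}\ge J^{1/16}. \]
Define two matrices by $SU:=(U_2,U_3,U_4,0)$ and $EU:=(0,0,0,U_1)$. With $D:=-i\de_t$, we consider the operator
\[ \mathcal Pw:=\de_sw-Dw-b\,(S-x^{-2}E)Dw-b\,Ew. \]
For an integer $j\in[J,2J]$, the function $e^{j^2\zeta}U(s)$ lies in the kernel of $\mathcal P$ exactly when
\begin{equation}\label{eq:ode}
U'=b\Big(j^2S+\Big(1-\frac{j^2}{x^2}\Big)E\Big)U.
\end{equation}
On the window $I_j:=\{s:1\le x-j\le5\}$ we have $b=J^{-1/8}$. There the largest eigenvalue of the matrix in brackets is
\begin{equation}\label{eq:sigma}
\sigma_j:=\Big(j^6\Big(1-\frac{j^2}{x^2}\Big)\Big)^{1/4}=\big(2j^5(x-j)\big)^{1/4}\big(1+O(J^{-1})\big).
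\end{equation}

\begin{lemma}[shape of the modes]\label{modes}
For each $j$ there is a real solution $U^j$ of \eqref{eq:ode} on $[0,L]$ such that, on $I_j$, we have $U^j_1>0$ and
\begin{equation}\label{eq:shape}
U^j_i=\Big(\frac{\sigma_j}{j^2}\Big)^{i-1}U^j_1\,\big(1+O(\Lambda^{-1})\big)\quad\text{for }i=2,3,4.
\end{equation}
In particular, on $I_j$,
\begin{equation}\label{eq:rate}
|U^j|=U_1^j\big(1+O(J^{-3/4})\big),\qquad(\log U_1^j)'=b\sigma_j\big(1+O(\Lambda^{-1})\big).
\end{equation}
\end{lemma}

\begin{proof}
On $I_j$ we set $Z_i:=(j^2/\sigma_j)^{i-1}U_i$. Then \eqref{eq:ode} becomes
\[ Z'=b\sigma_jPZ+HZ, \]
where $PZ:=(Z_2,Z_3,Z_4,Z_1)$ and $H:=-\frac{\sigma_j'}{\sigma_j}\operatorname{diag}(0,1,2,3)$. Since $x-j\ge1$, we have $|H|\le CJ/L$, whereas $b\sigma_j\ge cJ^{9/8}=c\Lambda J/L$.

We take the solution with $Z=\mathbf 1:=(1,1,1,1)$ at the smallest value of $s$ in $I_j$. Write $Z=\alpha\mathbf 1+\beta$ with $\beta\perp\mathbf 1$. The matrix $P$ fixes $\mathbf 1$ and preserves $\mathbf 1^\perp$, where
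\[ \langle P\beta,\beta\rangle=(\beta_1+\beta_3)(\beta_2+\beta_4)=-(\beta_1+\beta_3)^2\le0. \]
Hence, as long as $\alpha>0$ and $|\beta|\le\alpha$, we have $\alpha'\ge(b\sigma_j-CJ/L)\alpha$ and, almost everywhere, $|\beta|'\le C\alpha J/L$. This gives
\[ \Big(\frac{|\beta|}\alpha\Big)'\le\frac JL\Big(C-c\Lambda\frac{|\beta|}\alpha\Big). \]
For $J$ large it follows that $\alpha>0$ and $|\beta|\le C\Lambda^{-1}\alpha$ on all of $I_j$, which is \eqref{eq:shape}. We extend the solution to $[0,L]$ by the linear equation \eqref{eq:ode}. Finally, \eqref{eq:rate} follows from $\sigma_j/j^2=O(J^{-3/4})$ and $U_1'=bj^2U_2$.
\end{proof}

We let $w_j:=e^{j^2\zeta}U^j$. This function never vanishes and its norm depends only on $s$. Directly from \eqref{eq:ode}, on the whole cylinder we have
\begin{equation}\label{eq:crude}
\de_s\log|w_j|\ge\frac{J^2}2,\qquad|\nabla^rw_j|\le C_rJ^{2r}|w_j|.
\end{equation}
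Multiplying the modes successively by positive constants, we arrange that
\[ |w_{j+1}|=|w_j|\quad\text{at }x=j+4,\qquad\text{for }J\le j<2J. \]

\begin{lemma}[the higher mode takes over]\label{takeover}
Let $J\le j<2J$. Where $2\le x-j\le5$, the vectors $w_j$ and $w_{j+1}$ are linearly independent. Moreover,
\begin{align*}
|w_{j+1}|&\le2e^{-c\Lambda(j+4-x)}|w_j|&&\text{for }2\le x-j\le4,\\
|w_j|&\le2e^{-c\Lambda(x-j-4)}|w_{j+1}|&&\text{for }4\le x-j\le5.
\end{align*}
\end{lemma}

\begin{proof}
The range $2\le x-j\le5$ is $I_j\cap I_{j+1}$. Here \eqref{eq:sigma} gives
\[ \frac{\sigma_{j+1}}{\sigma_j}=\Big(\frac{x-j-1}{x-j}\Big)^{1/4}\big(1+O(J^{-1})\big)\le1-c. \]
By \eqref{eq:shape}, the ratio of the second component to the first is therefore different for the two modes. This proves their independence. By \eqref{eq:rate}, the first components satisfy
\[ \de_s\log\frac{|w_{j,1}|}{|w_{j+1,1}|}=-(2j+1)+b\sigma_j(1+O(\Lambda^{-1}))-b\sigma_{j+1}(1+O(\Lambda^{-1}))\ge cJ^{9/8}. \]
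We integrate this from $x=j+4$, using $|ds|=\frac L{2J}|dx|$ and the first part of \eqref{eq:rate}.
\end{proof}

\subsection{Switching between modes}

We now glue all the modes together.

\begin{proof}[Proof of Proposition \ref{block}]
Fix $\chi\in C^\infty_c((\frac83,\frac{13}3))$ with $0\le\chi\le1$ and $\chi=1$ on $[\frac{11}4,\frac{17}4]$. Let $\chi_j:=\chi(x-j)$, with two exceptions: we set $\chi_J:=1$ for $x\le J+3$ and $\chi_{2J}:=1$ for $x\ge2J+4$. We define
\[ w:=\sum_{j=J}^{2J}\chi_jw_j,\qquad e:=\mathcal Pw=\sum_{j=J}^{2J}(\de_s\chi_j)\,w_j. \]

\emph{Step 1.} At each point at least one cut-off equals $1$ and at most two are nonzero. If two are nonzero, they are $\chi_j$ and $\chi_{j+1}$ for some $j$, and $\frac{11}3<x-j<\frac{13}3$. Hence $w\neq0$ everywhere, by Lemma \ref{takeover}. Near $s=L$ only $w_J$ is present and near $s=0$ only $w_{2J}$ is present. As $b$ vanishes there, $U^J$ and $U^{2J}$ are constant near the respective ends. This proves (ii).

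\emph{Step 2.} Let $M(s):=|w_j|$ for $3\le x-j\le4$, extended by $|w_J|$ for $x\le J+3$ and by $|w_{2J}|$ for $x\ge2J+4$. Thanks to our normalization $M$ is continuous, and $(\log M)'\ge J^2/2$ by \eqref{eq:crude}. By Lemma \ref{takeover}, we have $|w_j|\le2M$ wherever $\chi_j\ne0$. Since the $r$-th derivatives of the cut-offs are $O((J/L)^r)$, we get
\begin{equation}\label{eq:wbound}
|\nabla^rw|\le C_rJ^{2r}M.
\end{equation}
As $M(0)=M_-$ and $M(L)=M_+$, (iii) follows.

\emph{Step 3.} The error $e$ is supported where, for some $J\le j<2J$, either $\frac{11}3\le x-j\le\frac{15}4$ or $\frac{17}4\le x-j\le\frac{13}3$. In the first range we have $\chi_j=1$, and the mode being cut off satisfies $|w_{j+1}|\le2e^{-c\Lambda/4}|w_j|$. In the second range the same holds with the two modes exchanged. So on the support of $e$ we have
\[ |w|\ge M/2,\qquad|\nabla^re|\le C_rJ^{2r+2}e^{-c\Lambda}M, \]
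for a new constant $c$. The smooth matrix $R:=|w|^{-2}e\,w^*$, where $w^*$ is the conjugate transpose, satisfies $Rw=e$. By \eqref{eq:wbound} and $\Lambda\ge J^{1/16}$,
\[ \|R\|_{C^r}\le C_rJ^{2r+2}e^{-c\Lambda}\le C_rJ^{-1/8}. \]

\emph{Step 4.} Let $N:=b(S-x^{-2}E)$. Since $\de_s-D=2\db$ and $D=\de-\db$, the identity $\mathcal Pw=Rw$ reads
\[ (2+N)\,\db w=N\,\de w+(bE+R)w. \]
This is \eqref{eq:system} with $\mu:=(2+N)^{-1}N$ and $\nu:=(2+N)^{-1}(bE+R)$. Both are supported in $\{\frac23<x/J<\frac73\}=\{\frac L{12}<s<\frac{11L}{12}\}$. The estimate in (i) follows from Step 3 and the definition of $b$.
\end{proof}

\section{Solutions vanishing on a continuum}\label{contsec}

\begin{definition}[full continuum]
A \emph{full continuum} is a compact connected set $K\subset\C$, with more than one point, such that $\C\setminus K$ is connected. We let $d(z):=\dist(z,K)$ and $K_\rho:=\{0<d<\rho\}$. \hfill\qedsymbol
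\end{definition}

Given a full continuum $K$, the Riemann mapping theorem provides a conformal map $\Phi$ of $\C\setminus K$ onto the exterior of the closed unit disk, with $\Phi(\infty)=\infty$. Thus
\[ \zeta=s+it:=\log\Phi \]
identifies $\C\setminus K$ with the half-cylinder $\mathcal Z:=(0,\infty)\times S^1$, and $s(z)\to0$ exactly when $d(z)\to0$.

\begin{thm}[two-valued solutions vanishing on $K$]\label{twovalued}
Let $K\subset\D$ be a full continuum, $r\ge2$ and $\eta>0$. There are $\mu\in C^\infty_c(\D,\C^{4\times4})$ with $\|\mu\|_{C^r}<\eta$, a holomorphic function $h$ on $\C\setminus K$ and a smooth map $w:\C\setminus K\to\C^4\setminus\{0\}$ such that, setting $W:=\pm\sqrt h\,w$, the following hold.
\begin{itemize}
\item[(i)] The zeros of $h$ are simple and lie in $\D$, and $h$ has winding number $1$ along $\de\D$. Near each zero of $h$, and near $\C\setminus\D$, we have $\mu=0$ and $w$ is holomorphic.
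\item[(ii)] Away from the zeros of $h$, each local branch of $W$ solves $\db W=\mu\,\de W$. Moreover, $|\nabla W|<\eta$ wherever $\mu\ne0$.
\item[(iii)] We have $\int_{\D\setminus K}|\nabla W|^2<\eta$ and, for every $k$,
\[ \sup_{K_\rho}|W|+\int_{K_\rho}|\nabla W|^2=O(\rho^k)\quad\text{as }\rho\to0. \]
\item[(iv)] Every neighborhood of a point of $\de K$ contains infinitely many disjoint closed disks in $\C\setminus K$, each containing exactly three zeros of $h$, all in its interior.
\end{itemize}
\end{thm}

\begin{proof}
Let $q_0$ be a large integer, to be fixed in Step 4. From the start we require that $\{s\le1/q_0\}\subset\D$. In Steps 1--3 all derivatives are taken with respect to $\zeta$.

\emph{Step 1.} For $q\ge q_0$ let $\mathcal Z_q:=[\frac1{q+1},\frac1q]\times S^1$. We apply Proposition \ref{block} successively on these cylinders, with
\[ J=2^q,\qquad L=\frac1{q(q+1)}. \]
This is allowed if $q_0$ is large. The final frequency $4J^2$ of one cylinder is the initial frequency of the next one, so we can use the vector $v'$ of each step as the vector $v$ of the following step. For $s\ge1/q_0$ we continue the solution as a constant multiple of $e^{4^{q_0}\zeta}$, with vanishing coefficients.

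We obtain a smooth, nowhere vanishing solution $w_0$ of \eqref{eq:system} on $\mathcal Z$, with coefficients $\mu_0,\nu_0$. These vanish near each circle $\{s=1/q\}$, and
\begin{equation}\label{eq:coeff}
\|\mu_0\|_{C^k(\mathcal Z_q)}+\|\nu_0\|_{C^k(\mathcal Z_q)}\le C_k2^{-q/8}q^{2k}.
\end{equation}
Across $\mathcal Z_q$ the norm of $w_0$ drops at least by the factor $\exp\big(-\frac{4^q}{2q(q+1)}\big)$. Hence Proposition \ref{block}(iii) gives
\begin{equation}\label{eq:flat}
|w_0|+|\nabla w_0|=O(s^k)\quad\text{as }s\to0,\text{ for every }k.
\end{equation}

\emph{Step 2.} We now choose the branch points. Let $(p_i)_{i\ge1}$ be a dense sequence in $\de K$. For each $i$, pick a point outside $K$ within distance $1/i$ of $p_i$. The segment joining it to $p_i$ crosses every level curve $\{s=1/q\}$ with $q$ large. We can thus find increasing integers $q_i>\max\{q_0,2^i\}$ and points of $\{s=1/q_i\}$ within distance $1/i$ of $p_i$.

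Around these points we take disjoint closed disks $B_i\subset\D\setminus K$, of radius less than $1/i$, such that $B_i$ meets no other curve $\{s=1/q\}$. In the interior of $B_i$ we select three distinct points of $\{s=1/q_i\}$. Let $\mathcal A\subset\mathcal Z$ be the set of all the selected points, so that $\sum_{a\in\mathcal A}\re a\le3$. We define
\[ h:=e^\zeta\prod_{a\in\mathcal A}\frac{e^\zeta-e^a}{e^\zeta-e^{-\bar a}}. \]
Each factor is $1+O(\re a/s)$ and has modulus at most $e^{\re a}$. Therefore $h$ is holomorphic on $\mathcal Z$, satisfies $|h|\le Ce^s$, and has simple zeros exactly at the points of $\mathcal A$. Since $\de K$ has no isolated points, every tail of $(p_i)$ is dense in it, and (iv) follows. The function $h/\Phi$ is holomorphic and nonzero on $\{|z|\ge1\}\cup\{\infty\}$, so $h$ has winding number $1$ along $\de\D$.

\emph{Step 3.} Each local branch of $W_0:=\pm\sqrt h\,w_0$ satisfies
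\[ \db W_0=\mu_0\,\de W_0+\nu_1W_0,\qquad\nu_1:=\nu_0-\frac{h'}{2h}\mu_0. \]
Here $\nu_1$ vanishes near $\mathcal A$, and
\[ \frac{h'}h=1+\sum_{a\in\mathcal A}\frac{e^\zeta(e^a-e^{-\bar a})}{(e^\zeta-e^a)(e^\zeta-e^{-\bar a})}. \]
By Proposition \ref{block}(i), the set $\mathcal Z_q\cap\spt\mu_0$ has distance at least $cq^{-2}$ from $\mathcal A$. On its $\frac c2q^{-2}$-neighborhood we then have $|h'/h|\le Cq^3$. By Cauchy's estimates,
\begin{equation}\label{eq:logder}
|\nabla^k(h'/h)|\le C_kq^{2k+3}\quad\text{on }\mathcal Z_q\cap\spt\mu_0.
\end{equation}
Let us write $[g]_k:=\sup_{\mathcal Z}s^{-k}\max_{i\le k}|\nabla^ig|$. From \eqref{eq:coeff} and \eqref{eq:logder} we get
\begin{equation}\label{eq:small}
[\mu_0]_k+[\nu_1]_k\le C_k\sup_{q\ge q_0}2^{-q/8}q^{3k+3},
\end{equation}
with constants independent of $q_0$. The right-hand side is finite and tends to zero as $q_0\to\infty$.

We also need bounds on $W_0$. By \eqref{eq:flat} and \eqref{eq:logder}, for every $k$,
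\begin{equation}\label{eq:Wflat}
|W_0|=O(s^k)\ \text{ as }s\to0,\qquad|\nabla W_0|=O(s^k)\ \text{ on }\spt\mu_0.
\end{equation}
Moreover, $|\nabla\sqrt h|^2=\frac12\Delta|h|$. Testing this identity with a cut-off supported in $\{\frac1{4q}<s<\frac2q\}$, we find $\int_{\mathcal Z_q}|\nabla\sqrt h|^2\le Cq^2$. Together with \eqref{eq:flat}, this gives
\begin{equation}\label{eq:Wenergy}
\int_{\{s<\rho\}}|\nabla W_0|^2=O(\rho^k)\quad\text{as }\rho\to0,\text{ for every }k.
\end{equation}

\emph{Step 4.} We return to the variable $z$. The function $W_1:=W_0\circ\zeta$ solves
\[ \db W_1=\mu_2\,\de W_1+\nu_2W_1,\qquad\mu_2:=\frac{\overline{\zeta'}}{\zeta'}\,\mu_0\circ\zeta,\quad\nu_2:=\overline{\zeta'}\,\nu_1\circ\zeta. \]
By Lemma \ref{transplant} and \eqref{eq:small}, $\mu_2$ and $\nu_2$ extend by zero to elements of $C^\infty_c(\D)$, whose $C^{r+1}$ norms tend to zero as $q_0\to\infty$. For $q_0$ large, Lemma \ref{gauge} provides a smooth matrix $G$ on $\C$ with
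\[ \db G=\mu_2\,\de G+\nu_2G,\qquad\|G-I\|_{C^{r+1}}\le\tfrac12. \]
We set
\[ \mu:=G^{-1}\mu_2G,\qquad w:=\lambda\,G^{-1}(w_0\circ\zeta),\qquad W=\lambda\,G^{-1}W_1, \]
with a constant $\lambda>0$, and we fix $q_0$ so large that $\|\mu\|_{C^r}<\eta$. Substituting $W_1=\lambda^{-1}GW$ in its equation, the terms of order zero cancel and we are left with $\db W=\mu\,\de W$. Near the zeros of $h$ and near $\C\setminus\D$ we have $\mu_0=\nu_0=0$, so $G$ and $w$ are holomorphic there. This completes the proof of (i).

Finally, Lemma \ref{transplant} gives $s\le Cd^{1/2}$ and $|\zeta'|\le Cs^{-2}$ in $\D\setminus K$. By \eqref{eq:Wflat}, $\nabla W$ is then bounded on $\{\mu\neq0\}$. By \eqref{eq:Wflat}, \eqref{eq:Wenergy} and the conformal invariance of the Dirichlet integral, the decay in (iii) holds and $\int_{\D\setminus K}|\nabla W|^2<\infty$. The two remaining inequalities in (ii) and (iii) follow by taking $\lambda$ small.
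\end{proof}

\section{Minimizers with a prescribed singular set}\label{gensec}

We can now prove the main result. In the following statement, $\iota(z)$ is the point with coordinates $(z,y,f)=(z,0,\delta z^2/2)$, or $(z,y)=(z,0)$ in the reduced setting. Products with $\R^{m-2}$ refer to the variable $\tau$, and the remaining coordinates are zero.

\begin{thm}[prescribed singular set]\label{main}
Let $m\ge2$, $n\ge10$, $r\ge2$ and $\eps>0$, and let $K\subset\D$ be a full continuum. There are $\delta\in(0,\eps)$, an even, translation invariant, uniformly convex integrand $F$ with $\|F-1\|_{C^r}<\eps$, and a smooth connected embedded oriented surface $\Sigma$, disjoint from $\iota(K)$, such that
\[ T:=\cur{\Sigma\times\R^{m-2}}+2\cur{\iota(K)\times\R^{m-2}} \]
is an $F$-minimizing cycle, calibrated by $\Omega$. Moreover:
\begin{itemize}
\item[(i)] $\Sing T=\iota(\de K)\times\R^{m-2}$;
\item[(ii)] $\Sigma$ has infinite genus in every neighborhood of every point of $\iota(\de K)$;
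\item[(iii)] the area of $\Sigma\cap\{|z|<1\}$ is at most $2|\D\setminus K|+\eps$;
\item[(iv)] $\Sigma\cap\{|z|=1\}$ is a real analytic Jordan curve.
\end{itemize}
In the reduced setting $n\ge8$, the same holds for an integrand which depends on the point.
\end{thm}

\begin{proof}
Fix $0<\delta<\min\{\delta_0,\eps\}$ with $2\pi\delta^2<\eps/2$. Let $\eta<\min\{\delta,\eps/2\}$ be so small that Proposition \ref{integrand} applies whenever $\|\mu\|_{C^r}<\eta$. Let $\mu,h,w,W$ be given by Theorem \ref{twovalued}, and let $F$ be the corresponding integrand.

\emph{Step 1.} Since the zeros of $h$ are simple,
\[ X:=\{(z,u)\in(\C\setminus K)\times\C:u^2=h(z)\} \]
is a Riemann surface, and a branched double cover of $\C\setminus K$. It is connected, as $h$ has zeros. Consider the map
\[ Y:X\to\C\times\C^4,\qquad Y(z,u):=(z,u\,w(z)). \]
It is injective, because $w\neq0$. It is an immersion: where $u\ne0$ the function $z$ is a local coordinate on $X$, while where $u=0$ we have $dz=0$ and $dY=(0,w\,du)$. It is also proper as a map into $(\C\setminus K)\times\C^4$. Hence $\Sigma_0:=Y(X)$ is a smooth connected embedded surface, namely the graph of $W$. By Theorem \ref{twovalued}(iii), it has locally finite area in $\C\times\C^4$ and
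\[ \overline{\Sigma_0}\setminus\Sigma_0=\de K\times\{0\}. \]
We let $\Sigma$ be its image under $(z,y)\mapsto(z,y,\delta z^2/2)$. In the reduced setting we let $\Sigma:=\Sigma_0$.

\emph{Step 2.} We claim that $T_0:=\cur{\Sigma_0}+2\cur{K\times\{0\}}$ has no boundary. For small $\rho$, let $\theta_\rho:=\min\{1,(d/\rho-1)^+\}$ and
\[ Y_\rho(z,u):=(z,\theta_\rho(z)\,u\,w(z)),\qquad T_\rho:=(Y_\rho)_\#\cur X+2\cur{K\times\{0\}}. \]
Over $\{d<\rho\}$ the current $T_\rho$ coincides with $2\cur{\C\times\{0\}}$. Over $\C\setminus K$ it is the image of a surface without boundary under a proper, locally Lipschitz map. So $\de T_\rho=0$. On the other hand,
\[ \mathbf M(T_\rho-T_0)\le C\int_{K_{2\rho}}\big(1+|\nabla W|^2+\rho^{-2}|W|^2\big)\to0\quad\text{as }\rho\to0, \]
by Theorem \ref{twovalued}(iii) and the fact that $|K_{2\rho}|\to0$. The claim follows, and $T$ is a locally integral cycle.

\emph{Step 3.} At $\|T\|$-a.e. point, the tangent plane to $T$ is the graph of a map $A_{z,\xi}$ as in Proposition \ref{integrand}. Indeed, over $K$ this holds with $\xi=0$. Over $\C\setminus K$, apart from the zeros of $h$, it holds with $\xi=\de W(z)$ for a branch of $W$, because $\db W=\mu\,\de W$. In the second case, either $\mu(z)=0$ or $|\nabla W(z)|<\delta$. Thus $F=\Omega$ on these planes, and $T$ is $F$-minimizing by Remark \ref{calib}.

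\emph{Step 4.} The double cover of a disk branched at three points is a torus with one hole. Since $W\to0$ at $K$, statement (ii) follows from Theorem \ref{twovalued}(iv).

The current $T$ is regular over $\C\setminus K$ and over the interior of $K$. Suppose that it were regular at a point of $\iota(\de K)\times\R^{m-2}$. Then its support would be a smooth manifold near this point, invariant under translations in $\tau$. Its section at constant $\tau$ would be a smooth surface, hence locally a disk, which contradicts (ii). This proves (i).

The area element of each sheet of $\Sigma$ over $\D\setminus K$ is at most $1+\frac12|\nabla W|^2+\delta^2$, which gives (iii). Finally, $W$ is holomorphic near $\de\D$ and its two branches are exchanged along this circle, since $h$ has odd winding number. This gives (iv).
\end{proof}

\begin{rmk}[density two]
By Theorem \ref{twovalued}(iii), both the height and the Dirichlet energy of $W$ vanish to infinite order at each point of $\de K$. Hence, at each singular point, $T$ has a unique tangent cone, which is a plane with multiplicity two. \hfill\qedsymbol
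\end{rmk}

\begin{rmk}[arcs of large area]\label{arcs}
For every $\eps>0$ there is a simple arc $K\subset\D$ with $|\D\setminus K|<\eps$. Arcs of positive area go back to Osgood \cite{Osg}. To get the stated bound, take a compact totally disconnected subset of $\D$ of almost full measure and pass an arc in $\D$ through it, by the Denjoy--Riesz theorem. An arc is a full continuum and coincides with its topological boundary. \hfill\qedsymbol
\end{rmk}

\begin{corollary}[singular sets of positive measure]\label{positive}
If $K$ is an arc with $|K|>0$, the minimizer of Theorem \ref{main} has $\mathcal H^m(\Sing T)>0$. The integral varifold induced by $T$ is stationary for $F$ and has the same singular set.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem \ref{main}(i). As $F$ is even, it defines a functional on varifolds. If $\psi_t$ is the flow of a compactly supported vector field, then $(\psi_t)_\#T-T$ is an integral cycle with compact support, and $(\psi_t)_\#T$ induces the pushforward of the varifold of $T$. Minimality then forces the first variation to vanish. The argument for Theorem \ref{main}(i) only involved the support, so it applies to the varifold as well.
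\end{proof}

\section{An application to Plateau's problem}\label{platsec}

Existence of one singular minimizer does not exclude that the same boundary also spans a regular one. We now rule this out, for $m=2$ and $n=8$.

\begin{thm}[a unique singular solution]\label{plateau}
Let $K\subset\D$ be a full continuum, $r\ge2$ and $\eps>0$. There are an even, uniformly convex integrand $F_1$ in $\R^{10}$, with $\|F_1-1\|_{C^r}<\eps$, and a real analytic Jordan curve $\Gamma$, such that exactly one integral current $T_1$ minimizes $\mathbf F_1$ among those with boundary $\cur\Gamma$. Its singular set is $\de K\times\{0\}$.

If $K$ is a suitable arc, the regular part of $T_1$ is a connected surface of infinite genus and
\[ \|T_1\|(\Sing T_1)>(1-\eps)\,\mathbf M(T_1). \]
\end{thm}

\begin{proof}
We apply Theorem \ref{main} in the reduced setting, with a smaller $\eps$, and we let
\[ T_1:=T\res\{|z|<1\},\qquad\Gamma:=\Sigma\cap\{|z|=1\}. \]
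Then $\de T_1=\cur\Gamma$. Choose a smooth function $\varrho\ge0$ on $\R^{10}$, with small $C^r$ norm, whose zero set is exactly $\spt T$. We set $F_1:=(1+\varrho)F$. For every integral current $T'$ with $\de T'=\cur\Gamma$,
\[ \mathbf F_1(T')\ge\mathbf F(T')\ge T'(\Omega)=T_1(\Omega)=\mathbf F_1(T_1). \]
So $T_1$ is a minimizer, and any other minimizer $T'$ is supported in $\spt T$.

For such a $T'$, the compactly supported cycle $T'-T_1$ has constant multiplicity on the connected surface $\Sigma$, by the constancy theorem \cite[4.1.31]{Fed}. This multiplicity is zero, as $\Sigma$ is unbounded. Hence $T'-T_1$ is a two-dimensional cycle supported in a compact subset of the plane $\C\times\{0\}$. By the constancy theorem again, it vanishes.

If $K$ is an arc, the regular part of $T_1$ is $\Sigma\cap\{|z|<1\}$. It is a branched double cover of the connected set $\D\setminus K$, with at least one branch point, so it is connected. The remaining claims follow from Theorem \ref{main}(ii)--(iii) and Remark \ref{arcs}, since $\|T_1\|(\Sing T_1)=2|K|$.
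\end{proof}

\begin{rmk}[nonconstant multiplicity]
If $K$ is a closed disk, the unique minimizer has multiplicity one near its boundary and multiplicity two on an open planar region. For the area, a minimizer with a smooth connected boundary of multiplicity one has multiplicity one almost everywhere, by De Lellis, De Philippis, Hirsch and Massaccesi \cite{DDHM}. So this constancy property is also lost under small perturbations of the integrand. \hfill\qedsymbol
\end{rmk}

\appendix
\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{definition}{0}
\setcounter{equation}{0}

We prove here the two classical facts used in Step 4 of the proof of Theorem \ref{twovalued}. We keep the notation of Section \ref{contsec}. In the first lemma the constants depend on $K$.

\begin{lemma}[transplanting flat functions]\label{transplant}
In $\D\setminus K$ we have $s^2\le Cd$ and
\[ |\nabla^i\zeta'|\le C_is^{-2i-2},\qquad\big|\nabla^i(\overline{\zeta'}/\zeta')\big|\le C_is^{-2i}. \]
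Let $g$ be smooth on $\mathcal Z$, with $[g]_k<\infty$ for all $k$. Assume that $g=0$ for $s\ge s_0$, where $\{s\le s_0\}\subset\D$. Then $\overline{\zeta'}\,g\circ\zeta$ and $(\overline{\zeta'}/\zeta')\,g\circ\zeta$ extend by zero to elements of $C^\infty_c(\D)$, with $C^r$ norm at most $C_r[g]_{2r+2}$.
\end{lemma}

\begin{proof}
Let $\psi:=\Phi^{-1}$. The distortion theorem for univalent maps of the exterior of the disk gives $|\psi'(\xi)|\ge c(1-|\xi|^{-2})$ (see \cite[Chapter~3]{Pom}). By Koebe's one-quarter theorem, $d(\psi(\xi))\ge\frac14(|\xi|-1)|\psi'(\xi)|$. Hence $d\ge cs^2$ in $\D\setminus K$.

On the disk with center $z$ and radius $d(z)$, the function $s$ is positive and harmonic, and any branch of $\zeta$ is univalent. So $|\zeta'|\le Cs/d\le C/d$ and, by Koebe's distortion theorem, $|\zeta''/\zeta'|\le C/d$. Cauchy's estimates then give $|\nabla^i\zeta'|\le C_id^{-i-1}$ and $|\nabla^i(\overline{\zeta'}/\zeta')|\le C_id^{-i}$, which imply the stated bounds.

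By the chain rule, the derivatives up to order $r$ of the two functions are at most $C_r[g]_k\,s^{k-2r-2}$, for every $k\ge2r+2$. Since $s^2\le Cd$, all of them vanish faster than any power of $d$. The extensions by zero are therefore smooth, and the choice $k=2r+2$ gives the estimate.
\end{proof}

The last lemma is a form of the similarity principle of Bers and Vekua.

\begin{lemmaplaceholder}
\end{lemmaplaceholder}
\begin{lemma}[removing the term of order zero]\label{gauge}
If $\mu,\nu\in C^\infty_c(\D,\C^{4\times4})$ have small enough $C^{r+1}$ norms, there is a smooth $G:\C\to\C^{4\times4}$ with $\db G=\mu\,\de G+\nu G$ and $\|G-I\|_{C^{r+1}}\le\frac12$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the Banach space of matrix-valued $C^{r,1/2}$ functions on $\C$ supported in $\overline\D$. The Cauchy transform $\mathcal C$ maps $\mathcal B$ boundedly into $C^{r+1,1/2}(\C)$, and $\db\,\mathcal Cg=g$. For $G=I+\mathcal Cg$ the equation becomes
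\[ g=\mu\,\de\,\mathcal Cg+\nu\,\mathcal Cg+\nu. \]
For small coefficients the right-hand side is a contraction of $\mathcal B$, and its fixed point has small norm. The resulting $G$ solves an elliptic system with smooth coefficients, so it is smooth.
\end{proof}

\end{document}
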